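\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{observation}[lemma]{Observation}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\rt}{\mathrm{root}}

\title{Polylogarithmic Collective Exploration of Arbitrary Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In collective exploration, a team of $k$ agents has to visit all vertices of an
unknown graph in as few rounds as possible. We give a deterministic algorithm
that is $O(\log^2 n)$-competitive on every $n$-vertex graph, for every $k$.
Polylogarithmic ratios for all team sizes were known for trees and for restricted
grids. We combine strategies for subtrees in the way Fiat and Mendel combine
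algorithms for unfair metrical task systems, and we introduce a rounding method
that turns the resulting fractional strategy into a team.
\end{abstract}

\section{Introduction}

Collective exploration was introduced by Fraigniaud, G\k{a}sieniec, Kowalski and
Pelc~\cite{FGKP06}. A team of $k$ agents starts at the root of an unknown graph.
In each round every agent may cross one edge, and an agent that enters a vertex
learns the names of its neighbors. The goal is to visit all the vertices. If there
are $n$ vertices and the farthest is at distance $D$ from the root, then a team
with a map needs $\Theta(n/k+D)$ rounds. The competitive ratio of an algorithm
measures its number of rounds against this quantity.

Most of the work on the problem concerns \emph{trees}. The ratio $O(k/\log k)$
of~\cite{FGKP06} was improved by Cosson~\cite{Cos24}, and then to $O(\sqrt k)$ by
Cosson and Massouli\'e~\cite{CM24a}, who recently obtained a polylogarithmic
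ratio~\cite{CM26}. Dynia, {\L}opusza\'nski and Schindelhauer~\cite{DLS07} proved a
lower bound of $\Omega(\log k/\log\log k)$ for deterministic algorithms, on trees
of size polynomial in $k$.

Much less is known for \emph{general graphs}. Depth-first search is
$O(k)$-competitive, and a multi-agent version is studied in~\cite{BCGX11}.
Dereniowski, Disser, Kosowski, Paj\k{a}k and Uzna\'nski~\cite{DDKPU15} explore any
graph in $O(D)$ rounds, but they need $k=Dn^{1+\varepsilon}$ agents. Ortolf and
Schindelhauer~\cite{OS12} obtain the ratio $O(\log^2 n)$ on grids with rectangular
obstacles. Cosson, Massouli\'e and Viennot~\cite{CMV23} explore a graph with $m$
edges in $2m/k+O(D^2\log k)$ rounds, provided the agents are told their true
distance from the root. To our knowledge, no ratio $n^{o(1)}$ was known that holds
for all graphs and all team sizes.

In this paper we show that general graphs admit a polylogarithmic ratio. Our
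algorithm is deterministic, knows neither $n$ nor $D$, and finishes in
\[
 O\Bigl(\frac nk\log^2(2D)+D\log^2 n\Bigr)
\]
rounds. Its competitive ratio is therefore $O(\log^2 n)$, and also
$O(\log^2(2kD))$. In particular, the ratio is $O(\log^2 k)$ on graphs of any size
whose radius is polynomial in $k$. The same ratios hold when the agents see only
port numbers and must traverse every edge. We do not obtain a ratio that is
polylogarithmic in $k$ alone for unrestricted $D$.

The difficulty with cycles is that distances shrink during exploration. The
spanning tree that the agents discover may be far deeper than the graph. One can
restore the depth by making a new copy of a vertex whenever a new route to it
appears, but the resulting tree is far larger than the graph. Running a tree
algorithm on either tree loses a polynomial factor. We therefore treat depth and
size separately.

To handle depth, we move a probability distribution on the tree of copies. Its
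cost depends only logarithmically on the size of that tree. The tree has many
levels and no separation of scales, and here we use the idea of Fiat and
Mendel~\cite{FM03} for combining algorithms for unfair metrical task systems: a
subspace is represented to its parent by the \emph{online} cost of its own
algorithm, suitably scaled, and not by its optimal cost. The overheads of
different levels then add up instead of multiplying.

To handle size, we round the distribution in the graph itself, and forget the tree
of copies. We show that \emph{any} way of moving a distribution along the
unexplored boundary at total cost $M$ can be converted into a $k$-agent algorithm
that takes $O(M+(n/k)\log^2(2D))$ rounds, provided the distribution stays within
distance $O(D)$ of the root. This rounding theorem is the main new ingredient.

\paragraph{Outline of the paper}
Section~\ref{sec:prelim} defines the model and fractional strategies.
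Section~\ref{sec:comb} proves the combining theorem and derives a fractional
strategy for graphs. Section~\ref{sec:round} proves the rounding theorem.
Section~\ref{sec:app} puts the two together.

\section{Preliminaries}\label{sec:prelim}

Let $G$ be a connected undirected graph with $n\ge2$ vertices, edges of unit length
and root $o$. Let $D=\max_v\dist_G(o,v)$. We use the model of~\cite{DDKPU15} with
global communication. Vertices have distinct names, rounds are synchronous, the
agents share all their information, and any number of them may use the same vertex
or edge. We write $\log$ for $\log_2$.

A vertex is \emph{open} once it has been visited. An edge is \emph{known} if it has
an open endpoint. A vertex is known if it is $o$ or an endpoint of a known edge.
The \emph{frontier} consists of the known vertices that are not open.

When several vertices are opened in one round, we process them one at a time in
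arbitrary order. Exploration is thus a sequence of $n$ \emph{steps}. Let $F_t$ be
the frontier after step $t$, with $F_0=\{o\}$. Step $t$ opens a vertex
$v_t\in F_{t-1}$, and step~1 takes place before the first round. Let $d_t$ be the
shortest-path metric of the known graph after step $t$. The distance between two
known vertices never increases with $t$.

\begin{observation}\label{obs:opt}
Every team, even one with a map, needs at least $\max\{D,(n-1)/k\}$ rounds.
\end{observation}

The \emph{transportation distance} between two probability measures on a metric
space is the least expected distance between $X$ and $Y$, over all couplings
$(X,Y)$ of the measures. We write $W_t$ for this distance under $d_t$.

\begin{definition}
A \emph{fractional strategy} chooses, after each step $t\le n-1$, a probability
measure $\mu_t$ on $F_t$, using only the information revealed so far. It is
\emph{$(M,\rho)$-bounded} on $G$ if, for every order in which frontier vertices
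may be opened,
\[
 \sum_{t=1}^{n-1}W_t(\mu_{t-1},\mu_t)\le M,
 \qquad\text{and}\qquad
 d_t(o,z)\le\rho\ \text{ for all $t$ and all $z\in\supp\mu_t$.}
\]
\end{definition}

Since the bounds hold for every order, they hold when the order is produced by
agents who follow the strategy.

\begin{definition}
A \emph{growing tree} is a rooted tree with edge lengths. It starts as a single
node and changes by two operations.
\begin{enumerate}
\item \emph{Sprouting}: a leaf receives one or more children, on edges of length at
least $1$.
\item \emph{Deletion}: a leaf, other than the only one, is removed together with
all ancestors that have no other leaf below them.
\end{enumerate}
An algorithm maintains a distribution on the leaves. For each operation it pays
the transportation distance between the old and new distributions, measured in the
larger of the two trees.
\end{definition}

This is a variant of the evolving tree game of Bubeck, Coester and
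Rabani~\cite{BCR22}. The \emph{depth} of a node is its distance from the root.

\section{A Combining Theorem for Growing Trees}\label{sec:comb}

Consider a node whose children each run an algorithm on their own subtree. The node
has to divide its probability among the children. One could do so according to the
offline optimum of each subtree, which is the depth of its shallowest leaf. But the
algorithm of a subtree can pay a great deal while this optimum does not change.

Following~\cite{FM03}, each subtree reports a different number: the potential that
pays for its own online movement. The parent sees only these numbers, and the
probability of a leaf is the product of the probabilities chosen along its path. A
node that gives probability $p$ to a child will add an overhead proportional to
$\ln(1/p)$. These overheads telescope along a path, whatever the edge lengths are.

\begin{theorem}\label{th:comb}
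Let $q\ge2$ and $\Delta\ge1$. There is an algorithm, whose distribution depends only
on $q$ and the current tree, with the following property. If at most $e^q$ nodes
are ever created and all leaves always have depth at most $\Delta$, then its total
cost is $O(q^2\Delta)$.
\end{theorem}

Closely related bounds for trees are obtained by regularization
in~\cite{BCR22,BCC25} and in the work on tree exploration~\cite{CM24a,CM26}; see
also the unfair gluing of~\cite{BCLL21}. We do not regard Theorem~\ref{th:comb}
itself as the novel part of the paper. We prove it in full because we need it for
an arbitrary order of operations and arbitrary edge lengths.

\subsection{The Construction of the Combined Algorithm}

Let $\ell_v$ be the length of the edge above a node $v$, with $\ell_{\rt}=0$. Define,
from the leaves upward,
\[
 R_v=\ell_v+P_v,\qquad
 P_v=\begin{cases}
 0&\text{if $v$ is a leaf,}\\[2pt]
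 \bigl(\sum_{c\text{ child of }v}R_c^{-q}\bigr)^{-1/q}&\text{otherwise.}
 \end{cases}
\]
The number $R_v$ is the one that $v$ reports to its parent. A node $v$ gives its
child $c$ the conditional probability
\[
 p_c=(P_v/R_c)^q .
\]
These sum to $1$ over the children of $v$. Let $x_v$ be the product of the
conditional probabilities on the path from the root to $v$, with $x_{\rt}=1$. The
algorithm puts probability $x_z$ on each leaf $z$.

\subsection{Proof of Theorem~\ref{th:comb}}

All trees in this subsection have at most $e^q$ nodes. Let
$E_v=\sum_u\ell_u x_u/x_v$, where $u$ ranges over $v$ and its descendants. This is
the expected distance from the top of the edge above $v$ to the algorithm's leaf,
given that the leaf lies below $v$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item $R_{\rt}$ is at most the depth of every leaf.
\item $x_z^{1/q}\ell_z\le R_{\rt}$ for every leaf $z$.
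\item $E_v\le eR_v$ for every node $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a child $c$ of $v$ we have $P_v=p_c^{1/q}R_c$. Hence
$p_c^{1/q}R_c\le R_v\le\ell_v+R_c$. Applying these inequalities along a path gives
the first two claims.

Let $w_v\le e^q$ be the number of leaves in the subtree of $v$. We show by induction
that $E_v\le w_v^{1/q}R_v$. For a leaf this is an equality. Otherwise, by H\"older's
inequality,
\[
 E_v=\ell_v+\sum_c p_cE_c
 \le\ell_v+P_v\sum_c p_c^{1-1/q}w_c^{1/q}
 \le\ell_v+P_vw_v^{1/q}\le w_v^{1/q}R_v .\qedhere
\]
\end{proof}

We will simulate both operations by \emph{stretching} leaves. To stretch a leaf $z$
is to increase $\ell_z$ continuously at unit rate, while the mass of $z$ rides on
the tip of its edge. A dot denotes the derivative with respect to $\ell_z$. On a
tree, the transportation distance is the integral, over all points, of the absolute
difference between the masses below the point. So the distribution moves with speed
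\[
 S=x_z+\sum_v\ell_v|\dot x_v| .
\]

\begin{lemma}\label{lem:speed}
While $z$ is stretched, $\dot R_{\rt}=x_z^{1+1/q}$ and
$S\le 11\,q\,x_z\ln(e/x_z)$.
\end{lemma}
\begin{proof}
For a child $c$ of $v$ we have $\partial P_v/\partial R_c=p_c^{1+1/q}$. By the chain
rule, every proper ancestor $v$ of $z$ satisfies
\begin{equation}\label{eq:chain}
 \dot P_v=\dot R_v=(x_z/x_v)^{1+1/q}.
\end{equation}
This gives the first claim, which is trivial if $z$ is the root.

Conditional probabilities change only at the children of proper ancestors of $z$.
The product rule gives
\begin{equation}\label{eq:product}
 \sum_u\ell_u|\dot x_u|\le\sum_{v}\;x_v\sum_{c\text{ child of }v}|\dot p_c|\,E_c ,
\end{equation}
where $v$ ranges over the proper ancestors of $z$. Fix such a $v$, and let $a$ be
its child on the path to $z$. For the other children $c$ the number $R_c$ is
constant, so
\[
 \dot p_c=q\,p_c\,\dot P_v/P_v\quad(c\ne a),\qquad
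 \dot p_a=-q\,(1-p_a)\,\dot P_v/P_v .
\]
By Lemma~\ref{lem:basic}, every child satisfies $E_c\le eP_vp_c^{-1/q}$. By
\eqref{eq:chain}, $x_v\dot P_v=x_z(x_z/x_v)^{1/q}\le x_zp_a^{1/q}$. The term of $v$
in \eqref{eq:product} is therefore at most
\[
 e\,q\,x_z\Bigl((1-p_a)+\sum_{c\neq a}p_c^{1-1/q}\Bigr).
\]
For every $p\in[0,1]$ we have $p^{1-1/q}\le e(p+e^{-q})$, as one sees by comparing
$p$ with $e^{-q}$. Over all $v$ there are at most $e^q$ children $c$ off the path.
Moreover,
\[
 \sum_v(1-p_a)\le\sum_v\ln(1/p_a)=\ln(1/x_z).
\]
Altogether,
\[
 S\le x_z+e\,q\,x_z\bigl((1+e)\ln(1/x_z)+e\bigr)\le11\,q\,x_z\ln(e/x_z).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:stretch}
Consider a stretch, of finite or infinite length, during which $R_{\rt}\le\Delta$.
If it increases $R_{\rt}$ by $g$, then its cost is
$O\bigl(q^2(g+\Delta e^{-q})\bigr)$.
\end{lemma}
\begin{proof}
While $x_z\ge e^{-q}$ we have $x_z\ln(e/x_z)\le e(1+q)x_z^{1+1/q}$. By
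Lemma~\ref{lem:speed}, this part of the stretch costs $O(q^2g)$.

The function $x\ln(e/x)$ is increasing on $(0,1]$. Hence the part with $x_z<e^{-q}$
and $\ell_z\le e\Delta$ costs at most $11q(1+q)e^{-q}\cdot e\Delta$.

Finally, if $\ell_z=e\Delta u$ with $u>1$, then Lemma~\ref{lem:basic} gives
$x_z\le e^{-q}u^{-q}$. This part costs at most
\[
 11q\cdot e\Delta\, e^{-q}\int_1^\infty u^{-q}(1+q+q\ln u)\,du
 =11q\cdot e\Delta\, e^{-q}\Bigl(\frac{q+1}{q-1}+\frac q{(q-1)^2}\Bigr),
\]
and the last factor is at most $5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:comb}]
To delete $z$, stretch it to infinity. Another leaf has depth at most $\Delta$, so
$R_{\rt}\le\Delta$ throughout. By Lemma~\ref{lem:basic}, $x_z\ell_z\to0$. Thus the
distribution converges, in transportation distance, to that of the tree without
$z$. The value $R_{\rt}$ converges to its new value as well.

To give a leaf $z$ its $b$ children, let $\varepsilon=e^{-q}$ and first stretch $z$
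by $\varepsilon b^{-1/q}$. Then replace the added segment by $b$ edges of length
$\varepsilon$. This leaves $R_z$ unchanged, so only the mass of $z$ moves, at cost at
most $2\varepsilon$. Now stretch the children, one at a time, to their true lengths.
No leaf gets deeper than $\Delta$.

For each operation, the simulation takes place in a metric tree that contains the
old and new trees isometrically. By the triangle inequality its cost bounds the
cost of the operation. Each node is stretched at most three times. The value
$R_{\rt}$ starts at $0$, never decreases, and never exceeds $\Delta$. By
Lemma~\ref{lem:stretch}, the total cost is
\[
 O\bigl(q^2(\Delta+3e^q\cdot\Delta e^{-q})\bigr)+2\varepsilon e^q=O(q^2\Delta).\qedhere
\]
\end{proof}

\subsection{A Fractional Strategy for Graphs}

We now unfold the graph into a growing tree. The unfolding is in the spirit of the
reduction from layered graphs to layered trees in~\cite{FFKRRV98}.

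\begin{theorem}\label{th:frac}
There is a fractional strategy that is $\bigl(O(D\log^2n),\,2D\bigr)$-bounded on
every graph.
\end{theorem}
\begin{proof}
We maintain a tree $U_t$ whose nodes are copies of vertices, and whose leaves are
copies of frontier vertices. The tree $U_0$ is a single copy of $o$. At step
$t\le n-1$, take a shallowest leaf that is a copy of $v_t$. Give it one child for
every $z\in F_t$, on an edge of length $d_t(v_t,z)$. Then delete all other leaves
that are copies of $v_t$. After the step, every frontier vertex has a leaf copy, so
the next step is well defined.

If $n_t$ vertices are known after step $t$, then at most
$1+n_t(n_t-1)\le n_t^2$ nodes have been created. Since known distances never
increase, the tree distance between two nodes is at least the $d_t$-distance
between the vertices they copy.

We claim that $U_t$ has a leaf of depth at most $D$ for all $t\le n-1$. Fix a
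shortest path in $G$ from $o$ to a vertex that is not open after step $t$. For
$s\le t$, let $z_s$ be the first vertex of this path that is not open after step
$s$. We show by induction that $U_s$ has a leaf copy of $z_s$ of depth at most
$\dist_G(o,z_s)$. This holds for $s=0$. If $z_s=z_{s-1}$, then step $s$ does not
affect that copy. Otherwise $v_s=z_{s-1}$, and the part of the path from $v_s$ to
$z_s$ consists of known edges. The new copy of $z_s$ then has depth at most
\[
 \dist_G(o,v_s)+d_s(v_s,z_s)=\dist_G(o,z_s).
\]
The claim follows.

Let $\Delta_t\ge1$ be the least power of two that is at least the minimum leaf depth
of $U_t$. Let $q_t\ge2$ be the least power of two that is at least $2\ln n_t$. Both
are nondecreasing in $t$, with $\Delta_t\le2D$ and $q_t=O(\log n)$. Let $U_t^\Delta$
be the union of the root-to-leaf paths of $U_t$ that have length at most $\Delta$.
We take the distribution of Theorem~\ref{th:comb} on $U_t^{\Delta_t}$, with
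parameter $q_t$, and let $\mu_t$ be its image in $F_t$. Every vertex of
$\supp\mu_t$ is within known distance $\Delta_t\le 2D$ of $o$.

Fix a pair $(\Delta,q)$, and let $t$ be the last step at which it is used. The trees
$U_0^\Delta,\dots,U_t^\Delta$ are nonempty, and each arises from the previous one by
at most one sprouting followed by deletions. At most $n_t^2\le e^q$ nodes are
created. By Theorem~\ref{th:comb}, the steps that both begin and end with this pair
cost $O(q^2\Delta)$ in total. The step that switches to this pair costs at most
$2\Delta$, since both of its measures lie within distance $\Delta$ of $o$. Summing
over powers of two $\Delta\le2D$ and $q=O(\log n)$ gives $O(D\log^2n)$.
\end{proof}

\section{From Fractional Strategies to Teams}\label{sec:round}

The measure $\mu_t$ may be spread over far more than $k$ vertices. The agents cannot
simply follow samples of it: the vertices that get opened are exactly those they
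visit, so the samples would move much more than the measure does.

We give each agent a \emph{base} and a $1/k$ share of the measure. An agent whose
share reaches an unclaimed piece of the graph claims that piece and explores it.
The trip is charged to the size of the piece. If many agents find nothing to claim,
then their shares lie in few pieces. In that case they can exchange mass and move
their bases much closer to their new shares, and the move is charged to the
fractional strategy.

\begin{theorem}\label{th:round}
Every fractional strategy can be converted, for every $k\ge1$, into a deterministic
$k$-agent algorithm with the following property. If the strategy is
$(M,\rho)$-bounded on $G$, with $\rho\ge1$, then the algorithm explores $G$ in
\[
 O\Bigl(M+\frac nk\log^2(2\rho)\Bigr)
\]
rounds. The algorithm does not need to know $n$, $M$ or $\rho$.
\end{theorem}

Three earlier ideas enter the proof. Charging a trip to a subtree of comparable size
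comes from single-agent exploration~\cite{ABRS99,DKK06}. A transportation potential
is used in~\cite{CM24b} to round fractional algorithms for metrical task systems,
when the number of agents is at least the square of the number of states. The fact
that a vertex of an assignment polytope splits few items is used as
in~\cite{LST90}.

In this section $d$ and $\mu$ denote the current metric and the current measure.

\subsection{The Construction of the Team Algorithm}

\paragraph{Cells}
The \emph{discovery tree} $T$ joins each known vertex other than $o$ to the vertex
whose opening first revealed it. From step~1 on, frontier vertices are leaves of
$T$. For $j\ge1$ let $\sigma_j=3\cdot2^j$, and let $\sigma_0=0$.

For each $j\ge1$ we maintain a partition of the edges of $T$ into subtrees, the
\emph{cells of level $j$}. The edges at $o$ form the first cell. A frontier vertex
belongs to the cell that contains its edge. When the vertex is opened, the new edges
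of $T$ join that cell. Then, as long as some cell has at least $\sigma_j$ edges, we
split it into two new cells with at least $2^j$ edges each.

Such a split exists. Root the cell, and take a lowest vertex with at least $2^j$
edges below it. Each branch below this vertex has at most $2^j$ edges. Collect
branches until they have at least $2^j$ edges together. They then have fewer than
$2^{j+1}$ edges, and the remaining edges form a subtree.

The cells of level $0$ are the single frontier vertices. A cell is \emph{active} if
it has not been split and contains a frontier vertex.

\begin{observation}\label{obs:cells}
\begin{enumerate}
\item An active cell of level $j$ has diameter at most $\sigma_j$ under $d$.
\item A cell that becomes inactive stays inactive, since a cell grows only when one
of its frontier vertices is opened.
\item If $2^j\le n$, then at most $2n/2^j$ cells of level $j$ are ever created. For
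$j\ge1$, there are at most $n/2^j$ unsplit cells at the end, and each split turns
one cell into two.
\end{enumerate}
\end{observation}

\paragraph{Bases and shares}
Agent $i$ has a base $b_i$, which is a known vertex, and a \emph{share} $\nu_i$,
which is a probability measure on the frontier. We maintain $\sum_i\nu_i=k\mu$. The
potential is
\[
 \Phi=\sum_{i=1}^k\sum_z\nu_i(z)\,d(b_i,z).
\]
Before step~1 all bases and shares are at $o$, so $\Phi=0$. At step $t\le n-1$ we
take an optimal coupling $\pi$ of $\mu_{t-1}$ and $\mu_t$. In every share, we move
the fraction $\pi(z,z')/\mu_{t-1}(z)$ of the mass at $z$ to $z'$. This preserves the
invariant. Since known distances do not increase, it raises $\Phi$ by at most
$kW_t(\mu_{t-1},\mu_t)$. All steps together therefore raise $\Phi$ by at most $kM$.

Let $z\in\supp\nu_i$. The \emph{level} of the pair $(i,z)$ is $0$ if
$d(b_i,z)<17\sigma_1$. Otherwise it is the unique $j\ge1$ with
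\[
 17\sigma_j\le d(b_i,z)<34\sigma_j .
\]
Let $Q(i,z)$ be the active cell of that level to which $z$ belongs. Let $H$ be one
more than the highest level of a current pair.

Bases will always be chosen in the support of $\mu$, so $d(b_i,z)\le2\rho$. Hence
\begin{equation}\label{eq:H}
 H\le H^*:=1+\lfloor\log\rho\rfloor .
\end{equation}
Every level $j$ that occurs also satisfies $2^j\le n$.

\paragraph{Jobs}
An agent is \emph{idle}, \emph{working} or \emph{traveling}. An idle agent stands at
its base. Initially all agents are idle.

An idle agent $i$ starts a \emph{job} by claiming a cell $Q=Q(i,z)$. It walks to $z$
along a currently shortest known path. It then traverses $Q$ in depth-first order,
including the edges that join $Q$ in the meantime. As soon as $Q$ is inactive,
whoever caused this, the agent retraces its walk to its base. It is working during
the entire job, and idle afterwards. A claim is never withdrawn.

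\medskip\noindent\textsc{Algorithm Team.} Until the frontier is empty, each round
consists of three parts.
\begin{enumerate}
\item While there are an idle agent $i$ and a vertex $z\in\supp\nu_i$ such that
$Q(i,z)$ is unclaimed, agent $i$ starts a job on $Q(i,z)$.
\item If at least $k/2$ agents are idle and at most $k/(32H)$ are working, apply
Lemma~\ref{lem:reloc} below. Each agent that receives a new base becomes traveling.
It follows a currently shortest known path to the new base, and becomes idle on
arrival.
\item Every working or traveling agent crosses one edge. For each vertex opened,
update the cells, the measure $\mu$ and the shares.
\end{enumerate}

\subsection{Proof of Theorem~\ref{th:round}}

\begin{lemma}\label{lem:jobs}
At any time, the number of claimed active cells is at most the number of working
agents. The sum, over all rounds, of the number of working agents is at most
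$432\,nH^*$.
\end{lemma}
\begin{proof}
A cell gains edges at a vertex only when that vertex is opened. So once the agent
has reached a vertex of its cell $Q$, the edges of $Q$ at that vertex no longer
change, unless $Q$ is split. The depth-first traversal therefore cannot end while
$Q$ is active. This proves the first claim.

For a cell of level $j\ge1$, the agent reaches $z$ in fewer than $34\sigma_j$ rounds
and traverses $Q$ for fewer than $2\sigma_j$ rounds. With the return, the job lasts
at most $72\sigma_j=216\cdot2^j$ rounds. A job of level $0$ lasts at most
$2\cdot17\sigma_1=204$ rounds, so the same bound holds. Each cell is claimed at most
once. By Observation~\ref{obs:cells}, the jobs of one level last at most $432\,n$
rounds in total. There are at most $H^*$ levels.
\end{proof}

The next lemma is the heart of the proof. Exchanging mass inside a cell can increase
$\Phi$, by an amount proportional to the diameter of the cell. A little mass in a
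very large cell could thus cancel the gains in all the small cells. To prevent this,
we leave the top levels untouched, down to the first level that carries enough mass
to pay for the errors.

\begin{lemma}\label{lem:reloc}
Suppose that after part~1 of a round, at least $k/2$ agents are idle and at most
$k/(32H)$ are working. Then the idle agents can exchange mass, preserving
$\sum_i\nu_i$, and at least $k/8$ of them can be given new bases in $\supp\mu$, so
that the following holds. Each new base differs from the old one, and $\Phi$
decreases by at least $L/4$, where $L$ is the sum of the distances between the old
and new bases.
\end{lemma}
\begin{proof}
Throughout the proof, levels and the cells $Q(i,z)$ refer to the state before the
exchange. Let $N\le k/(32H)$ be the number of working agents. For an idle agent $i$,
every cell $Q(i,z)$ is active and claimed. By Lemma~\ref{lem:jobs}, at most $N$
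distinct cells occur in this way. In particular $N\ge1$.

\emph{Choosing a level.} Start with the set $I$ of all idle agents, and consider
$j=H-1,H-2,\dots,0$ in turn. Let $a_j$ be the total mass of level $j$ in the shares
of the agents currently in $I$. If $a_j\ge2N$, stop. Otherwise remove from $I$ every
agent that has more than $1/4$ of its mass at levels $j$ and above.

Each removed agent contributed more than $1/4$ to the sum of the numbers $a_j$ that
were less than $2N$. So at most $8NH\le k/4$ agents are removed. If the process did
not stop, it would remove all of the at least $k/2$ idle agents. Hence it stops at
some level $j$.

Call mass of level at most $j$ \emph{near}, and the rest \emph{far}. At this point:
\begin{itemize}
\item $|I|\ge k/4$;
\item each $i\in I$ has near mass $m_i\ge3/4$;
\item the agents of $I$ hold mass at least $2N$ of level exactly $j$.
\end{itemize}

\emph{Exchanging mass.} For $i\in I$ and a cell $Q$ of level at most $j$, let
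$y_{iQ}$ be the $\nu_i$-mass of the vertices $z$ with $Q(i,z)=Q$. Ignore cells for
which all $y_{iQ}$ vanish. For each remaining cell choose a vertex
$c_Q\in\supp\mu$ that belongs to $Q$. Write $\sigma_Q=\sigma_h$ if $Q$ has level
$h$. If $y_{iQ}>0$, then
\begin{equation}\label{eq:far}
 d(b_i,c_Q)\ge16\,\sigma_Q\qquad\text{and}\qquad d(b_i,c_Q)\ge1 .
\end{equation}
The first inequality follows from the definition of levels and the diameter bound.
The second holds because the base of an idle agent is open, while $c_Q$ is not.

Consider the polytope of nonnegative matrices that have the same row and column sums
as $y$, and whose support is contained in that of $y$. Let $y'$ be a vertex of this
polytope that minimizes $\sum_{i,Q}y'_{iQ}\,d(b_i,c_Q)$. The support of $y'$ is a
forest in the bipartite graph of agents and cells, since otherwise $y'$ could be
perturbed in both directions around a cycle. So it has fewer than $|I|+N$ edges.

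Every agent of $I$ has at least one edge. Call the agent \emph{pure} if it has
exactly one, and \emph{split} otherwise. Fewer than $N$ agents are split. Hence at
least $k/4-k/32\ge k/8$ agents are pure.

For each $Q$, pool the mass counted in column $Q$ of $y$, and give agent $i$ a part
of the pool of mass $y'_{iQ}$. Far mass is not touched. Each share still has total
mass $1$, and the sum of the shares is unchanged. A pure agent $i$, with its single
cell $Q_i$, receives the new base $c_{Q_i}$. Put $\delta_i=d(b_i,c_{Q_i})$, where
$b_i$ is the old base. Then $L=\sum_{i\text{ pure}}\delta_i$, and $\delta_i\ge1$ by
\eqref{eq:far}.

\emph{The change in potential.} Before the exchange, the near mass contributed at
least
\[
 \sum_{i,Q}y_{iQ}\bigl(d(b_i,c_Q)-\sigma_Q\bigr)
 \ge\sum_{i,Q}y'_{iQ}\bigl(d(b_i,c_Q)-\sigma_Q\bigr)
\]
to $\Phi$. Here we used the optimality of $y'$ and the equality of column sums.
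Afterwards, the near mass of a split agent $i$ contributes at most
$\sum_Qy'_{iQ}(d(b_i,c_Q)+\sigma_Q)$. The near mass of a pure agent contributes at
most $m_i\sigma_{Q_i}$, and the contribution of its far mass grows by at most
$(1-m_i)\delta_i$. So $\Phi$ changes by at most
\begin{equation}\label{eq:change}
 2\sum_{i,Q}y'_{iQ}\sigma_Q-\sum_{i\text{ pure}}(2m_i-1)\delta_i
 \;\le\;2\sum_{i,Q}y'_{iQ}\sigma_Q-\frac L2 .
\end{equation}

By \eqref{eq:far}, the pure agents contribute at most $L/16$ to
$\sum_{i,Q}y'_{iQ}\sigma_Q$. The split agents contribute at most $N\sigma_j$. The
columns of level $j$ have total mass at least $2N$, of which the split agents hold at
most $N$. Hence at least $N$ pure agents have a cell of level $j$, and
\eqref{eq:far} gives $L\ge16N\sigma_j$. So the split agents also contribute at most
$L/16$. The right side of \eqref{eq:change} is therefore at most
$L/4-L/2=-L/4$.
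\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:round}]
The potential starts at $0$, is never negative, and increases by at most $kM$ in
total. By Lemma~\ref{lem:reloc}, the bases move a total distance of at most $4kM$.
So the sum, over all rounds, of the number of traveling agents is at most $4kM$.

We claim that in part~3 of every round, either more than $k/(32H^*)$ agents are
working or at least $k/8$ are traveling. Suppose that at most $k/(32H^*)$ are
working. By \eqref{eq:H}, this is at most $k/(32H)$. If at least $k/2$ agents are
idle after part~1, then part~2 makes at least $k/8$ of them travel. Otherwise more
than $k/2-k/32$ agents are traveling already.

By Lemma~\ref{lem:jobs}, there are at most $32\cdot432\,n(H^*)^2/k$ rounds of the
first kind. There are at most $32M$ rounds of the second kind. The algorithm
therefore stops within the stated number of rounds. It stops only when the frontier
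is empty, and then every vertex has been visited.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{An $O(\log^2 n)$-Competitive Algorithm for Arbitrary Graphs}

\begin{theorem}\label{th:main}
For every $k\ge1$ there is a deterministic algorithm by which $k$ agents explore any
connected graph in
\[
 O\Bigl(\frac nk\log^2(2D)+D\log^2n\Bigr)
\]
rounds, without knowing $n$ or $D$. Its competitive ratio is
$O\bigl(\min\{\log^2n,\ \log^2(2kD)\}\bigr)$.
\end{theorem}
\begin{proof}
Apply Theorem~\ref{th:round} to the strategy of Theorem~\ref{th:frac}. Since $D<n$,
Observation~\ref{obs:opt} gives the ratio $O(\log^2n)$.

For the second ratio, if $n\le(2kD)^2$ then $\log n\le2\log(2kD)$. Otherwise
$D\log^2n\le\sqrt n\,\log^2n/k=O(n/k)$. In both cases the number of rounds is
$O\bigl((n/k+D)\log^2(2kD)\bigr)$.
\end{proof}

If the agents must return to the root, they can do so in $D$ more rounds, since the
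whole graph is known at the end.

\subsection{Exploring All Edges with Port Numbers}

In another common model, an agent sees only the name of its current vertex, the
numbered ports at that vertex, and the port by which it entered. The team must
traverse all $m$ edges. With a map this takes at least $\max\{m/k,D\}$ rounds.

\begin{theorem}
In this model, $k$ agents can deterministically traverse all edges of any connected
graph in $O\bigl((m/k)\log^2(2D)+D\log^2(2m)\bigr)$ rounds. The competitive ratio is
$O\bigl(\min\{\log^2(2m),\ \log^2(2kD)\}\bigr)$.
\end{theorem}
\begin{proof}
Replace each edge that joins port $p$ of $u$ to port $p'$ of $v$ by the path
$u,(u,p),(v,p'),v$. The new graph has at most $3m+1$ vertices, all within distance
$3D+1$ of the root. We simulate the algorithm of Theorem~\ref{th:main} on it.

A simulated agent at $u$ or at $(u,p)$ is represented by a real agent at $u$. A
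simulated move then needs at most one real move. The names of the neighbors of $u$
can be read at $u$. To learn the neighbors of $(u,p)$, the real agent crosses the
edge at port $p$ and comes back. So each simulated round takes at most three real
rounds. When all vertices $(u,p)$ have been opened, every edge has been traversed.
The ratio follows as in Theorem~\ref{th:main}.
\end{proof}

\section{Concluding Remarks}

We have shown that cycles do not prevent a polylogarithmic competitive ratio for
collective exploration. In terms of $n$, the optimal deterministic ratio for general
graphs now lies between the $\Omega(\log n/\log\log n)$ of~\cite{DLS07} and
$O(\log^2n)$.

Our ratio depends logarithmically on $D$, so for a fixed team and extremely deep
graphs it is no better than depth-first search. We leave open whether general graphs
admit a ratio that is polylogarithmic in $k$ alone. Both parts of the argument would
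have to change. The parameter $q$ grows with the number of copies, and the rounding
charges the size of the graph once for every distance scale.

The rounding also relies on synchronous rounds and on global communication. It would
be interesting to know whether either assumption can be removed at a polylogarithmic
cost.

\begin{thebibliography}{99}

\bibitem{ABRS99} B.~Awerbuch, M.~Betke, R.~L. Rivest, and M.~Singh,
\emph{Piecemeal graph exploration by a mobile robot}, Inform. and Comput., 152 (1999).

\bibitem{BCC25} X.~Bai, C.~Coester, and R.~Cosson,
\emph{Unweighted layered graph traversal: Passing a crown via entropy maximization},
in Proc. SODA, 2025.

\bibitem{BCGX11} P.~Brass, F.~Cabrera-Mora, A.~Gasparri, and J.~Xiao,
\emph{Multirobot tree and graph exploration}, IEEE Trans. Robotics, 27 (2011).

\bibitem{BCR22} S.~Bubeck, C.~Coester, and Y.~Rabani,
\emph{Shortest paths without a map, but with an entropic regularizer},
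in Proc. FOCS, 2022.

\bibitem{BCLL21} S.~Bubeck, M.~B. Cohen, J.~R. Lee, and Y.~T. Lee,
\emph{Metrical task systems on trees via mirror descent and unfair gluing},
SIAM J. Comput., 50 (2021).

\bibitem{Cos24} R.~Cosson,
\emph{Breaking the $k/\log k$ barrier in collective tree exploration via tree-mining},
in Proc. SODA, 2024.

\bibitem{CM24a} R.~Cosson and L.~Massouli\'e,
\emph{Collective tree exploration via potential function method}, in Proc. ITCS, 2024.

\bibitem{CM24b} R.~Cosson and L.~Massouli\'e,
\emph{Barely random algorithms and collective metrical task systems},
in Proc. NeurIPS, 2024.

\bibitem{CM26} R.~Cosson and L.~Massouli\'e,
\emph{Polylogarithmic collective tree exploration}, arXiv:2609.26789, 2026.

\bibitem{CMV23} R.~Cosson, L.~Massouli\'e, and L.~Viennot,
\emph{Efficient collaborative tree exploration with breadth-first depth-next},
in Proc. DISC, 2023.

\bibitem{DDKPU15} D.~Dereniowski, Y.~Disser, A.~Kosowski, D.~Paj\k{a}k, and
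P.~Uzna\'nski, \emph{Fast collaborative graph exploration},
Inform. and Comput., 243 (2015).

\bibitem{DKK06} C.~A. Duncan, S.~G. Kobourov, and V.~S.~A. Kumar,
\emph{Optimal constrained graph exploration}, ACM Trans. Algorithms, 2 (2006).

\bibitem{DLS07} M.~Dynia, J.~{\L}opusza\'nski, and C.~Schindelhauer,
\emph{Why robots need maps}, in Proc. SIROCCO, 2007.

\bibitem{FFKRRV98} A.~Fiat, D.~P. Foster, H.~Karloff, Y.~Rabani, Y.~Ravid, and
S.~Vishwanathan, \emph{Competitive algorithms for layered graph traversal},
SIAM J. Comput., 28 (1998).

\bibitem{FM03} A.~Fiat and M.~Mendel,
\emph{Better algorithms for unfair metrical task systems and applications},
SIAM J. Comput., 32 (2003).

\bibitem{FGKP06} P.~Fraigniaud, L.~G\k{a}sieniec, D.~R. Kowalski, and A.~Pelc,
\emph{Collective tree exploration}, Networks, 48 (2006).

\bibitem{LST90} J.~K. Lenstra, D.~B. Shmoys, and \'E.~Tardos,
\emph{Approximation algorithms for scheduling unrelated parallel machines},
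Math. Programming, 46 (1990).

\bibitem{OS12} C.~Ortolf and C.~Schindelhauer,
\emph{Online multi-robot exploration of grid graphs with rectangular obstacles},
in Proc. SPAA, 2012.

\end{thebibliography}

\end{document}
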